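\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Zl}{\overline{\mathbb{Z}}_\ell}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}

\begin{document}
\title{On parameters of Hecke algebras in arbitrary residue characteristic}
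\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field whose residue field has $q$ elements and characteristic $p$. Lusztig conjectured that the affine Hecke algebra of any Bernstein block of $G$ has the parameters of a unipotent block. Ohara proved this for tamely ramified $G$ when $p$ is prime to the order of the Weyl group, and Solleveld proved it for all $p$ for many simple groups.

We prove, with no hypothesis on $G$ or $p$, that every parameter is an integral power of $q$. We then prove Lusztig's conjecture, for every $p$, for all groups without a factor of type $E_7$ or $E_8$. For $E_7$ and $E_8$ we prove it apart from an explicit list of rank-two cases with $p\le 7$, which remain open.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$, and let $G$ be a connected reductive $F$-group. A Bernstein block of $G$ is specified by a Levi subgroup $M$ and an irreducible supercuspidal representation $\sigma$ of $M$, taken up to unramified twist. Solleveld \cite{Sol22} attached to the block an affine Hecke algebra which, once extended by a twisted group algebra, largely governs it. The root system $\Sigma$ of this algebra and its parameters $q_s=q^{L(s)}$ are read off from the zeros and poles of Harish-Chandra's $\mu$-function. The construction needs no types, but it produces the $L(s)$ only as positive real numbers.

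We call a weight function $L$ on an irreducible affine Weyl group \emph{unipotent} if it is a positive integer multiple of one that arises from a unipotent block in \cite{Lus95,Lus02}. The multiples account for Weil restrictions.

\begin{conjecture}[{\cite[\S1(a)]{Lus20}, in the form of \cite[Conjecture A]{Sol25}}]\label{conj}
For each irreducible component of $\Sigma$, \textup{(i)} the weight function $L$ takes integer values, and \textup{(ii)} it is unipotent.
\end{conjecture}

Two general results are known. Ohara \cite[Theorems 4.4.1 and 4.6.2]{Oha25} proved the conjecture for depth-zero blocks, and for all blocks if $G$ is tamely ramified and $p$ is prime to the order of its absolute Weyl group. He works with Hecke algebras of types, which have the same parameters by \cite[Corollary 7.21]{Oha24}. Solleveld \cite{Sol25} proved it case by case, for every $p$, for the simple groups other than the quaternionic classical groups, $E_7$ and $E_8$. For these three families and small $p$, the two results leave even part (i) open.

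Our first theorem settles part (i), by an argument that is uniform in $G$.

\begin{mainthm}\label{thmA}
For every $F$, every $G$ and every Bernstein block, all the parameters $q_s$ are integral powers of $q$.
\end{mainthm}

In particular, if $P=MN$ is a maximal parabolic subgroup and $\sigma$ is unitary supercuspidal, then every real $s$ for which $i_P^G(\sigma\otimes\delta_P^s)$ is reducible is rational. For generic $\sigma$ this is due to Shahidi \cite{Sha90}.

To state our result on part (ii), let $\Sigma'$ be a component of $\Sigma$, and take the smallest Levi subgroup containing $M$ and the root subgroups for $\Sigma'$. The simply connected cover of its derived group has exactly one $F$-simple factor that does not map into $M$. That factor is a Weil restriction of an absolutely simple group $G'$. Let $M'\subset G'$ be the preimage of $M$, and let $\sigma'$ be an irreducible constituent of the pullback of $\sigma$.

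\begin{mainthm}\label{thmB}
The weight function of $\Sigma'$ is unipotent, except possibly when all of the following hold.
\begin{enumerate}
\item $\Sigma'$ has type $B_2$ or $G_2$.
\item $G'$ is the non-split form of $E_7$, or $(G',M')$ has type $(E_7,D_4A_1)$, $(E_8,D_4A_2)$, $(E_8,D_6)$ or $(E_8,E_6)$.
\item $p\le 7$, and $\sigma'$ has positive depth.
\item If $F$ has characteristic zero, then $\sigma'$ is not generic.
\end{enumerate}
In particular, Conjecture \ref{conj} holds over every $F$ for every $G$ without a factor of type $E_7$ or $E_8$.
\end{mainthm}

The new cases of Theorem \ref{thmB} concern the quaternionic groups, $E_7$ and $E_8$. For the other simple groups we quote \cite{Sol25}, and condition 3 comes from \cite{Oha25}. We have not been able to decide part (ii) in the excepted cases.

\subsection*{Sketch of the proofs and the structure of the paper}

Section \ref{sec:cong} contains two congruences for $p$-adic integrals. The first is the fixed-point count behind the Brauer homomorphism, which Treumann and Venkatesh \cite{TV16} brought to $p$-adic groups. The second adapts Zalesskii's proof \cite{Zal72} that idempotents in group rings have rational trace.

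In Section \ref{sec:max} we take $M$ maximal, so that there are two parameters $q_0,q_1$, and argue in three steps. First, the $q_i$ are rational functions of Plancherel masses, and these masses are rational. Second, the $q_i$ are $\ell$-adic units for all $\ell\ne p$. Here we combine an idea of Dat \cite{Dat05} with a theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM24}. So the $q_i$ are powers of $p$, as they are for finite reductive groups \cite{HL80}. Third, the roots of unity of order $q-1$ act on the intertwining integrals. Counting fixed points shows that $q-1$ divides $(q_i-1)^2$, which forces $q_i$ to be a power of $q$. For quaternionic groups, a second fixed-point count gives a sharper divisibility. For intertwining operators over general coefficient rings, see \cite{Dat05,MT25}; we need only their expansions as power series.

Section \ref{sec:hecke} deduces the two theorems. The arguments for $E_7$ and $E_8$ use results of Shahidi and M{\oe}glin on reducibility points.

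\subsection*{General notation}

We use the same letter for an $F$-group and its group of $F$-points. Every Haar measure gives volume $1$ to some open pro-$p$ subgroup. Hence locally constant, compactly supported functions with values in a $\bZ[1/p]$-module can be integrated. The functors $i_P^G$ and $r_P$ are normalized.

The letter $\ell$ denotes a prime different from $p$, and we fix an isomorphism $\bC\simeq\Ql$. We write $\|\cdot\|$ for the Gauss norm on $\Ql(z)$. It is the multiplicative norm whose value on a polynomial is the largest $\ell$-adic absolute value of a coefficient. A rational function $r$ with $\|r\|\le1$ has a reduction $\bar r\in\Fl(z)$. A supercuspidal representation is integral, that is, has a stable admissible $\Zl$-lattice, if and only if its central character is integral \cite[II.4.12]{Vig96}.

\section{Two congruences for $p$-adic integrals}\label{sec:cong}

Let $U$ be a unipotent $F$-group on which a non-trivial cyclic $\ell$-group $C$ acts by automorphisms. Let $C_1\subset C$ be the subgroup of order $\ell$, put $U_1=U^{C_1}$, and write $C_g$ for the stabilizer of $g\in U$. Fix a $C$-stable compact open subgroup $U_0$, and give volume $1$ to $U_0\subset U$ and to $U_0\cap U_1\subset U_1$. Let $V$ be a $\bZ[1/p][C]$-module, and put $\Tr=\sum_{c\in C}c$.

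\begin{lemma}\label{lem:fixed}
Let $\psi\in C_c^\infty(U,V)$ be $C$-equivariant.
\begin{enumerate}
\item We have $\int_U\psi-\int_{U_1}\psi\in\Tr V$.
\item If $C$ acts trivially on $V$ and $\psi(g)\in|C_g|V$ for all $g$, then $\int_U\psi\in|C|V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $C$-stable open subgroup $U'\subset U_0$ under which $\psi$ is right invariant. Then $\int_U\psi=[U_0:U']^{-1}\sum_{U/U'}\psi$. As $U'$ is pro-$p$, a coset fixed by a subgroup $C'\subset C$ contains a $C'$-fixed point. In (2), the orbit of a coset with stabilizer $C'$ therefore contributes an element of $[C:C']\,|C'|V$.

In (1), the $C_1$-fixed cosets correspond to $U_1/(U'\cap U_1)$. The group $C$ permutes the other cosets freely, so they contribute an element of $\Tr V$. The same count in $U_0/U'$ gives $[U_0:U']\equiv[U_0\cap U_1:U'\cap U_1]$ modulo $|C|$. Since $|C|V^C\subset\Tr V$, the claim follows.
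\end{proof}

\begin{lemma}\label{lem:idem}
Let $G$ be reductive. If $\epsilon\in C_c^\infty(G,\bC)$ is idempotent under convolution, then $\epsilon(1)\in\bQ$.
\end{lemma}

\begin{proof}
Let $A\subset\bC$ be the ring generated by $1/p$ and the finitely many values of $\epsilon$. For almost all $\ell$, the group $G$ has no element of order $\ell$. For such an $\ell$, put $Y=\{(g_1,\dots,g_\ell): g_1\cdots g_\ell=1\}\simeq G^{\ell-1}$. Then
\[
\epsilon(1)=\epsilon^{*\ell}(1)=\int_Y\epsilon(g_1)\cdots\epsilon(g_\ell).
\]
The cyclic shift preserves the integrand, and it preserves the measure because $G$ is unimodular. Its only fixed point is $(1,\dots,1)$. Let $K$ be an open pro-$p$ subgroup on which $\epsilon$ is constant. The part of the support outside $K^\ell$ is the disjoint union of the $\ell$ shifts of a compact open set. Hence
\[
\epsilon(1)\equiv\vol(K)^{\ell-1}\epsilon(1)^\ell\equiv\epsilon(1)^\ell\pmod{\ell A}.
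\]
Suppose that $\epsilon(1)\notin\bQ$. As $A$ is finitely generated, some homomorphism from $A$ to a number field sends $\epsilon(1)$ to an irrational number $c$. The congruence shows that almost all primes split completely in $\bQ(c)$. This contradicts the Chebotarev density theorem.
\end{proof}

\section{Calculation of $q$-parameters for maximal Levi subgroups}\label{sec:max}

\subsection{The set-up}

Let $G$ be semisimple and simply connected, and let $P=MN$ and $\bar P=M\bar N$ be opposite maximal parabolic subgroups. Let $A_M$ be the split center of $M$. Let $\nu\colon M\to\bZ$ be the surjection that is a positive multiple of $-\log\delta_P$.

Let $\sigma$ be an irreducible unitary supercuspidal representation of $M$. For some $n\ge1$, the twists $\sigma\otimes z^\nu$ are classified by $X=z^n\in\bC^\times$. We denote them by $\sigma_X$ and put $I_X=i_P^G(\sigma_X)$. The composite $J_{P|\bar P}J_{\bar P|P}$ of the standard intertwining operators on $I_X$ is a scalar rational function $j$, and $\mu$ is a constant multiple of $j^{-1}$ \cite[IV.3, V.2]{Wal03}.

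Assume that $j$ is not constant. By Silberger's results, recalled in \cite[\S1]{Sol25}, we may twist $\sigma$ so that the following holds. The group $N_G(M)/M$ has a non-trivial element, this element fixes $\sigma$, and
\begin{equation}\label{eq:j}
j=c\,\frac{(1-uX)(1+vX)(1-uX^{-1})(1+vX^{-1})}{(1-X^2)(1-X^{-2})}
\end{equation}
with $c>0$, $0<u\le v\le1$ and $u<1$. Moreover $I_u$ is reducible, and so is $I_{-v}$ if $v<1$. The parameters of the Hecke algebra are
\[
q_1=(uv)^{-1}>1\qquad\text{and}\qquad q_0=v/u\ge1.
\]
The constituents of $r_PI_X$ are $\sigma_X$ and $\sigma_{1/X}$. The central character of $\sigma$ is quadratic on $A_M$, so $\sigma$ is integral for every $\ell$.

\subsection{Main result of this section}

\begin{proposition}\label{prop:main}
The numbers $q_0$ and $q_1$ are integral powers of $q$.
\end{proposition}

The proof occupies the next four subsections.

\subsection{Rationality}

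The relation between formal degrees and residues of $\mu$ used below is a case of Heiermann's formula \cite{Hei04}. We derive the little that we need.

\begin{lemma}\label{lem:rational}
We have $q_0,q_1\in\bQ$.
\end{lemma}

\begin{proof}
Put $\mu_0=c/j$, and write $\oint$ for the mean value over $|X|=1$. For $f$ in the component of $C_c^\infty(G)$ belonging to the block, the Plancherel formula \cite{Wal03} reads
\begin{equation}\label{eq:planch}
f(1)=C\oint\tr I_X(f)\,\mu_0(X)+\sum_\delta d(\delta)\tr\delta(f).
\end{equation}
Here $C>0$, and $\delta$ runs over the discrete series in the block. The formal degrees $d(\delta)$ are rational. Indeed, by the formula of Schneider and Stuhler \cite{SS97}, proved in general by Meyer \cite{Mey06}, $d(\delta)$ is a finite sum of terms $\pm\dim(\delta^{K'})/\vol(K'')$ with $K'$ and $K''$ compact open subgroups.

We have $\mu_0(0)=q_1$. The poles of $\mu_0$ in the closed unit disc are $u$ and, if $v<1$, $-v$. The residues of $\mu_0\,dX/X$ there are $-R_+$ and $-R_-$, where
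\[
R_+=\frac{q_1(q_0q_1-1)}{(1+q_0)(1+q_1)},\qquad R_-=\frac{q_1(q_1-q_0)}{(1+q_0)(1+q_1)}.
\]
Note that $R_-=0$ if $v=1$. Therefore
\[
m:=C\oint\mu_0=C(q_1-R_+-R_-)=\frac{2Cq_1}{1+q_1}.
\]

Let $K$ be a congruence subgroup with an Iwahori factorization such that $\sigma^{K\cap M}\ne0$. Let $\epsilon\in C_c^\infty(G)$ be the component of the idempotent $e_K$ in the block. Then \eqref{eq:planch} gives $\epsilon(1)=m\dim I_1^K+\sum_\delta d(\delta)\dim\delta^K$, where the sum is finite. By Lemma \ref{lem:idem}, $m$ is rational.

Choose $a\in A_M$ that strictly contracts $N$ and acts on $\sigma_X$ by $X^k$, with $k>0$. For $i\ge1$ and admissible $\pi$, Casselman's formula \cite[\S4]{Cas} gives
\[
\tr\pi(e_Ka^ie_K)=\delta_P(a)^{i/2}\tr\bigl(a^i\mid(r_P\pi)^{K\cap M}\bigr).
\]
By his square-integrability criterion, $r_P\delta=\sigma_{X_\delta}$ with $|X_\delta|<1$. The function $\epsilon\,a^ie_K$ is supported in $\operatorname{supp}(\epsilon)a^iK$, so it vanishes at $1$ for large $i$. Insert it in \eqref{eq:planch} and use $\mu_0(X)=\mu_0(X^{-1})$. For all large $i$ we obtain
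\[
\sum_\delta d(\delta)X_\delta^{ki}=-2C\oint X^{ki}\mu_0(X)=2CR_+u^{ki}+2CR_-(-v)^{ki}.
\]
Thus $2C(R_++R_-)$ is a sum of formal degrees, and so is $2CR_+$ if $u\ne v$. Now
\[
2C(R_++R_-)=m(q_1-1),\qquad 2CR_+=m\Bigl(q_1-\frac{1+q_1}{1+q_0}\Bigr).
\]
The first identity gives $q_1\in\bQ$. The second gives $q_0\in\bQ$ if $u\ne v$, and otherwise $q_0=1$.
\end{proof}

\subsection{Primes different from $p$}

We use \cite[Corollary 1.6]{DHKM24}: an irreducible $\Ql$-representation of $G$ is integral if and only if its supercuspidal support is integral. Bounding matrix coefficients $\ell$-adically by means of exponents is the method of \cite{Dat05}.

\begin{lemma}\label{lem:unit}
For every $\ell\ne p$, the numbers $u$ and $v$ are $\ell$-adic units. Hence $q_0$ and $q_1$ are powers of $p$.
\end{lemma}

\begin{proof}
Otherwise $I_Y$ is reducible for some $Y$ with $|Y|_\ell<1$. It then has an irreducible constituent $\pi$ with $r_P\pi=\sigma_Y$. As $\sigma_Y$ is not integral, it suffices to show that $\pi$ is integral.

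Realize $\pi$ over a finite extension of $\bQ_\ell$. Fix a minimal parabolic subgroup in $P$, with a maximal split torus in $M$, and a uniformizer $\varpi$. Let $K$ be a small congruence subgroup of a special maximal compact subgroup, and let $T_g$ be the operator $e_K\pi(g)$ on $\pi^K\ne0$. By the Cartan decomposition, every $T_g$ has the form $T_{g_1}T_{\lambda(\varpi)}T_{g_2}$, with $g_1,g_2$ in a fixed finite set and $\lambda$ a dominant cocharacter. The map $\lambda\mapsto T_{\lambda(\varpi)}$ is multiplicative on this finitely generated monoid.

Let $\lambda\ne0$. The non-zero eigenvalues of $T_{\lambda(\varpi)}$ are eigenvalues of $\lambda(\varpi)$ on the unnormalized Jacquet module for the standard parabolic subgroup defined by $\lambda$. Since $P$ and $\bar P$ are conjugate, this module vanishes unless that parabolic subgroup is $P$. In that case the eigenvalue is a unit times a positive power of $Y$.

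So all the eigenvalues are integral, and the $T_g$ form a bounded set. Consequently $\pi$ has a non-zero $\ell$-adically bounded matrix coefficient, and it embeds in the space of bounded smooth functions on $G$. The functions in $\pi$ with integral values form a stable admissible lattice. The last assertion now follows from Lemma \ref{lem:rational}.
\end{proof}

\subsection{A congruence modulo $q-1$}\label{subsec:formal}

In this subsection $G$ may be any reductive group, and $P=MN$ is maximal or equal to $G$. We let $\nu\colon M\to\bZ$ be a homomorphism that is a positive multiple of $-\log\delta_P$ on $M\cap G_{\mathrm{der}}$.

Fix a compact open subgroup $\bar N_0\subset\bar N$. Let $V$ be a smooth representation of $M$ over $\Ql$ or $\Fl$, and let $y\in V$. Define $f_y\colon G\to V[z^{\pm1}]$ to be zero outside $P\bar N_0$, and put
\[
f_y(gm\bar g)=z^{\nu(m)}my\quad(g\in N,\ m\in M,\ \bar g\in\bar N_0),\qquad
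F_y(h)=\int_{\bar N}f_y(\bar gh)\,d\bar g\in V((z)).
\]
The integral is taken coefficient by coefficient. This makes sense because $\nu$ of the Iwasawa $M$-component is proper and bounded below on $\bar N$.

For a rational function $r$, we say that $y$ \emph{has type} $r$ if there is a polynomial $Q\ne0$ such that $Qr$ is a Laurent polynomial, every coefficient of $QF_y|_N$ lies in $C_c^\infty(N,V)$, and
\begin{equation}\label{eq:type}
\int_NQF_y=Qr\cdot y
\end{equation}
coefficient by coefficient. Any non-zero multiple of $Q$ works as well, so a non-zero vector has at most one type. A homomorphism of representations sends a vector of type $r$ to a vector of type $r$.

If $V$ is irreducible over $\Ql\simeq\bC$, then every vector has type $j_G:=J_{P|\bar P}J_{\bar P|P}$, formed for $V\delta_P^{-1/2}\otimes z^\nu$. Indeed, the two integrals are the expansions of the two rational operators at $z=0$ and at $z=\infty$ \cite[IV.1]{Wal03}. If $V$ is integral, we take $\|Q\|=1$ and $y$ in a stable lattice. Then \eqref{eq:type} shows that $\|j_G\|\le1$, and that every vector in the reduction of the lattice has type $\bar j_G$. Changing the Haar measures multiplies $j_G$ by a power of $p$.

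\begin{lemma}\label{lem:cong}
Let $V$ be irreducible and integral, and suppose that $\ell^k$ divides $q-1$, with $k\ge1$. Then $\|j_G-p^i\|\le|\ell^k|_\ell$ for some $i\in\bZ$.
\end{lemma}

\begin{proof}
We use induction on $\dim N$, the case $N=1$ being trivial. Let $\lambda$ be the sum of the fundamental coweights for the absolute simple roots outside $M$. It is an $F$-cocharacter of $G_{\mathrm{ad}}$ that centralizes $M$ and has weight $1$ on some root space of $N$. Let $C$ be the image under $\lambda$ of the group of $\ell^k$-th roots of unity in $F$. It acts on $G$ and fixes $M$ pointwise.

The group $G_1=(G^{C_1})^\circ$ is reductive. It has the parabolic subgroup $MN_1$, which is maximal or all of $G_1$, and $N_1=N^{C_1}$ is smaller than $N$. So it suffices to prove $\|j_G-j_{G_1}\|\le|\ell^k|_\ell$, with measures normalized as in Lemma \ref{lem:fixed}.

Let $\Lambda\subset V$ be a stable lattice, on which we let $C$ act trivially, and let $y\in\Lambda$ have non-zero reduction. Take $\bar N_0$ to be $C$-stable. Let $F^1_y$ be the analogue of $F_y$ for $G_1$ and $\bar N_0\cap G_1$. Choose a single $Q$ with $\|Q\|=1$ that works for both groups. The functions $f_y$, $F_y$ and $F_y^1$ are $C$-invariant.

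For $g\in N_1$, apply Lemma \ref{lem:fixed}(1) to the action of $C_g\supset C_1$ on $\bar N$. It shows that the coefficients of $F_y(g)-F_y^1(g)$ lie in $|C_g|\Lambda$. Parts (1) and (2) of that lemma, applied to $N$ and $N_1$ respectively, now give
\[
Qj_G\,y=\int_NQF_y\equiv\int_{N_1}QF_y\equiv\int_{N_1}QF_y^1=Qj_{G_1}y\pmod{\ell^k\Lambda}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Put $A=v-u$ and $B=uv$. Then \eqref{eq:j} becomes
\[
(2-X^2-X^{-2})\,j=c\bigl(1+A^2+B^2+A(1-B)(X+X^{-1})-B(X^2+X^{-2})\bigr).
\]
Let $\ell^k$ divide $q-1$. Apply Lemma \ref{lem:cong} to $V=\sigma\delta_P^{1/2}$ and compare coefficients. We first get $cB\equiv p^i$, so $c$ is a unit by Lemma \ref{lem:unit}. We then get
\[
A(1-B)\equiv0,\qquad A^2+(1-B)^2\equiv0\pmod{\ell^k}.
\]
It follows that $A^2\equiv(1-B)^2\equiv0$: use the first congruence if $A$ and $1-B$ have the same valuation, and the second otherwise. Since $A=u(q_0-1)$ and $1-B=(q_1-1)/q_1$, we conclude that $q-1$ divides $(q_0-1)^2$ and $(q_1-1)^2$.

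Write $q=p^f$, let $p^e$ be $q_0$ or $q_1$, and put $g=\gcd(e,f)$. As $\gcd(p^e-1,p^f-1)=p^g-1$, the number $p^f-1$ divides $(p^g-1)^2$. If $g<f$, then $0<(p^g-1)^2<p^{2g}-1\le p^f-1$, which is impossible. Hence $f$ divides $e$.\qed

\subsection{A refinement for quaternionic groups}

Assume that $F$ has characteristic zero, and let $D$ be the quaternion division algebra over $F$. Let $G$ be the isometry group of a hermitian space over $D$, or the general spin group of a skew-hermitian space. Consider a maximal Levi subgroup $M=\GL_m(D)\times G_0$ and a supercuspidal representation $\sigma=\rho\otimes\sigma_0$ with non-constant $j$. Let $\nu$ be the valuation of the reduced norm on the first factor.

The function $j$ can be computed on the derived group. So, after a twist, $\sigma$ has central character of finite order and \eqref{eq:j} holds with $X$ a power of $z$. By Proposition \ref{prop:main}, $q_1=q^a$ and $q_0=q^b$ with $a,b\in\bZ$. Let $q^t$ be the parameter of the block of $\rho\otimes\rho$ in $\GL_{2m}(D)$.

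\begin{proposition}\label{prop:quat}
The integer $t$ divides $2a$ and $2b$.
\end{proposition}

\begin{proof}
We may assume that $t\ge3$. By Zsigmondy's theorem there is an odd prime $\ell$ modulo which $q$ has order $d=t$, unless $(q,t)=(2,6)$. In that case take $\ell=7$ and $d=3$. In either case it suffices to prove that $q_0^2\equiv q_1^2\equiv1$ modulo $\ell$. Let $\Lambda$ be a stable lattice in $\sigma\delta_P^{1/2}$, and let $\bar\Lambda$ be its reduction.

\emph{Step 1: there is an element $x\in\GL_m(D)$ of order $\ell$ such that $F[x]$ is a field and $T:=\bar\Lambda^x/\Tr\bar\Lambda$ is non-zero.} Here $\Tr$ is the sum of the powers of $x$.

We use the theory of simple types \cite{Sec05,SeSt08,MS14}. It provides a field $E\subset M_m(D)$ with centralizer $M_r(D')$, where $D'$ is a division algebra of degree at most $2$ over $E$, with residue field $k'$. It also provides a compact open subgroup $J=\GL_r(\mathcal O_{D'})J^1$, with $J^1$ pro-$p$ and $J/J^1=\GL_r(k')$, and a representation $\kappa$ of $J$ whose restriction $\eta$ to $J^1$ is irreducible. The $\eta$-isotypic part of $\rho$ is $\kappa\otimes\tau$, where $\tau$ is the sum of one or two irreducible cuspidal representations of $\GL_r(k')$. Finally, $q^t=|k'|^r$.

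Let $x\in\GL_r(\mathcal O_{D'})$ be a root of unity of order $\ell$ in an unramified extension of $E$ whose units map onto a Coxeter torus of $\GL_r(k')$. Let $e$ be the degree over $k'$ of the image of $x$, so that $e$ divides $\ell-1$. By Green's formula \cite{Gre55}, the value of a cuspidal character at $x$ is a fixed non-zero integer times a sum of $e$ roots of unity of order dividing $\ell$. A sum of such roots of unity is non-zero when the number of terms is prime to $\ell$. Hence $\tr\tau(x)\ne0$. Likewise $\tr\kappa(x)\ne0$, because $\dim\kappa$ is a power of $p$.

Let $\Lambda'\subset\Lambda$ be the part that is $\eta$-isotypic and fixed by a small open pro-$p$ subgroup of $G_0$. It is an $x$-stable direct summand of finite rank on which $x$ has non-zero trace. If $T$ were zero, then $\bar\Lambda'$ would be free over $\Fl[\langle x\rangle]$. Then $\Lambda'$ would be free over $\Zl[\langle x\rangle]$, and the trace would vanish.

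\emph{Step 2: passage to fixed points.} The field $F[x]$ is the unramified extension $F_d$ of degree $d$. If $d$ is odd, no two eigenvalues of $x\in\GL_m(D)$ are mutually inverse, so $N^x=\bar N^x=1$. Lemma \ref{lem:fixed}(1), applied to both integrals for a vector $y\in\bar\Lambda^x$ with non-zero image in $T$, then shows that $\bar j$ is a non-zero constant.

Suppose that $d$ is even, and put $m'=2m/d$. The centralizer of $x$ in the isometry group is the product of the isometry group of the space underlying $G_0$ and the quasi-split unitary group $\mathrm U(m',m')$ for $F_d/F_{d/2}$. Let $H$ be this unitary group, or its preimage in the spin case. It has opposite parabolic subgroups with unipotent radicals $N^x$ and $\bar N^x$. Their Levi factor $M_H$ is $\GL_{m'}(F_d)$, or $\GL_{m'}(F_d)\times F^\times$ in the spin case, and it acts smoothly on $T$.

Take $\bar N_0$ to be $x$-stable. For $y\in\bar\Lambda^x$ we have $f_y(xgx^{-1})=xf_y(g)$. Lemma \ref{lem:fixed}(1), applied on $\bar N$, shows that the image of $F_y|_{N^x}$ in $T((z))$ is the corresponding function for $H$. Applying it again on $N$, we find that every vector of $T$ has type $\bar j$ with respect to $H$.

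\emph{Step 3: for some $\xi\in\Fl^\times$, the product $\bar j(\xi X)\,\bar j(X)$ is a non-zero constant.} For odd $d$ this is clear, so let $d$ be even. Choose an irreducible subquotient $T'$ of $T$. Cuspidal $\Fl$-representations of general linear groups over local fields lift to supercuspidal $\Ql$-representations \cite[III.5.10]{Vig96}. So $T'$ occurs in the reduction of a representation $\Pi$ of $M_H$ that is induced from an integral supercuspidal representation. We twist the latter by a general unramified character with trivial reduction, so that $\Pi$ is irreducible and generic. By uniqueness of types in $T'$, we have $\bar j=\bar j_H$, where $j_H$ is formed for $\Pi$.

The Siegel parabolic subgroup of a unitary group gives rise to a single Langlands--Shahidi factor $\gamma(s)$, the Asai factor over $F_{d/2}$. It is a rational function $\Gamma$ of $Y=q^{-ds/2}=z^d$. Shahidi's formula for the Plancherel measure and the functional equation of $\gamma$ \cite[Theorem 3.5, Corollary 3.6]{Sha90} give
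\[
j_H=c_H\frac{\gamma(s+1)}{\gamma(s)}=c_H\frac{\Gamma(q^{-d/2}Y)}{\Gamma(Y)}.
\]
The constant $c_H$ comes from the normalizations of measures and Weyl group representatives. It is a root of unity times a power of $p^{1/2}$. Rescale $\Gamma$ so that $\|\Gamma\|=1$. Since $q^{d/2}\equiv-1$, we obtain $\bar j_H(-Y)\,\bar j_H(Y)=\bar c_H^{\,2}$, which proves the claim.

\emph{Step 4: conclusion.} We compute in $\Fl$. By \eqref{eq:j}, the poles of $\bar j$ are double and lie in $\{\pm1\}$. By Step 3, its zeros are double and lie in $\{\pm\xi\}$. If $u^2\ne1$, then $u$ and $u^{-1}$ are distinct zeros, so $u^{-1}=-u$. As these zeros are double, $-v=u^{\pm1}$. The same reasoning applies if $v^2\ne1$. Hence $u^2=v^2=\pm1$ in all cases, and $q_0^2=q_1^2=1$.
\end{proof}

\section{Parameters of affine Hecke algebras for general blocks}\label{sec:hecke}

\subsection{Review of \cite{Sol25}}

Let $G$, $M$ and $\sigma$ be arbitrary, and put $\mathfrak a_M=X_*(A_M)\otimes\mathbb R$. An indivisible root $\alpha$ of $A_M$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal, and hence a function $\mu_\alpha$. The root system $\Sigma$ consists of the $\alpha$ for which $\mu_\alpha$ is not constant. For $\alpha\in\Sigma$, the function $\mu_\alpha^{-1}$ has the form \eqref{eq:j}, where $X$ is the evaluation of unramified characters at an element $h_\alpha\in\mathfrak a_M$. The \emph{labels} of $\alpha$ are $a_\alpha=\log_qq_1$ and $b_\alpha=\log_qq_0$.

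If $b_\alpha=0$, the same formula holds for $(2h_\alpha,a_\alpha,a_\alpha)$, and we use this triple instead of $(h_\alpha,a_\alpha,0)$. With this convention all labels are positive, as in \cite{Lus20}. The $h_\alpha$ form a root system, and $a_\alpha=b_\alpha$ unless $h_\alpha$ is a short root in a component of type $B_r$, $r\ge1$. The affine Weyl group is $W(\Sigma)\ltimes\sum_\alpha\bZ h_\alpha$. On the parallel reflections belonging to $\alpha$, the weight function $L$ takes the values $a_\alpha$ and $b_\alpha$ alternately.

The triple $(h_\alpha,a_\alpha,b_\alpha)$ is now determined by $\mu_\alpha$ as a function on $\mathfrak a_M^*\otimes\bC$, the element $h_\alpha$ being determined by the periods. So it is unchanged by pullback to the simply connected cover of the derived group. A Weil restriction multiplies all labels by the residue degree. See \cite[\S2]{Sol25} for these reductions.

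\begin{proof}[Proof of Theorem \ref{thmA}]
For each $\alpha\in\Sigma$, apply Proposition \ref{prop:main} to the simply connected cover of the derived group of $M_\alpha$.
\end{proof}

\subsection{Some unipotent weight functions}

The following weight functions with integer labels are unipotent. See \cite{Lus95,Lus02}, and also \cite[Table 1]{Sol25} for (U1), (U2) and (U4).
\begin{description}
\item[(U1)] Any weight function for a simply laced root system, including $A_1$.
\item[(U2)] Type $B_r$ or $C_r$ with $r\ge2$, where the roots $e_i\pm e_j$ have both labels equal to $t$, the roots proportional to $e_i$ have labels $a$ and $b$, and $t$ divides $2a$ and $2b$. Dividing by $t$ or $t/2$ reduces this to $t\in\{1,2\}$.
\item[(U3)] The weights $(1,4,4,1)$ on $\widetilde C_3$. Here the $h_\alpha$ form a system $B_3$, with labels $4$ on long roots and $1$ on short roots. This is the block of split $E_7$ attached to the unipotent cuspidal representation of $D_4$.
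\item[(U4)] Type $G_2$, with labels in the ratio $1:1$, $1:3$ or $3:1$.
\end{description}

\subsection{The groups $E_7$ and $E_8$}

In this subsection $F$ has characteristic zero, $G$ is simply connected of type $E_7$ or $E_8$, and $\Sigma$ is irreducible and spans $\mathfrak a_M^*$. The groups $N_G(M)/M$ are tabulated in \cite{How80}. By the \emph{shape} of $\alpha$ we mean the type of the simple factor of $M_\alpha$ not contained in $M$, paired with the type of its intersection with $M$.

Suppose that $G$ is split, and give the coroots squared length $2$. Let $\bar\alpha\in\mathfrak a_M$ be the projection of the simple coroot of $M_\alpha$ outside $M$. Then $|\bar\alpha|^2$ is the quotient of the two Cartan determinants in the shape of $\alpha$. Write
\[
h_\alpha=n_\alpha\bar\alpha,\qquad a_\alpha=n_\alpha(x_\alpha+x'_\alpha),\qquad b_\alpha=n_\alpha(x_\alpha-x'_\alpha),\qquad x_\alpha>x'_\alpha\ge0.
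\]
Then $x_\alpha$, and $x'_\alpha$ if it is non-zero, are the positive reducibility points of the unitary twists of $\sigma$ in $M_\alpha$, measured along the fundamental weight. We use two results about them.
\begin{description}
\item[(S)] \cite[Theorem 8.1]{Sha90}. If $\sigma$ is generic, each such point is $1$ or $1/2$. The value $1/2$ requires a pole of the second Langlands--Shahidi $L$-function.
\item[(M)] \cite{Moe14}; see also \cite{AMS22}. Let $\sigma_0$ be a supercuspidal representation of split $\GSpin_8$. Let $\rho$ run over the supercuspidal representations of the groups $\GL_{d_\rho}(F)$ with $\mu(\rho\otimes\sigma_0)=0$, and let $x_\rho>0$ be the reducibility point of $\rho|\det|^s\otimes\sigma_0$. Then $x_\rho\in\frac12\bZ$, we have $x_\rho\in\bZ$ if $d_\rho=1$, and $\sum_\rho d_\rho\lfloor x_\rho^2\rfloor\le8$.
\end{description}

\begin{proposition}\label{prop:rank3}
If $\Sigma$ has type $B_r$ or $C_r$ with $r\ge3$, then $L$ is unipotent.
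\end{proposition}

\begin{proof}
Let $t$ be the label of the roots $\beta=e_i\pm e_j$. If $t\le2$, we are done by Theorem \ref{thmA} and (U2).

The roots $e_1-e_2$ and $e_2-e_3$ span a Levi subgroup in which $M$ has corank two. Its relative Weyl group contains $S_3$. It is not of type $G_2$, because no irreducible Weyl group of rank at least three contains two reflections whose product has order six. By \cite{How80}, the relevant simple factor and its intersection with $M$ therefore have type $(A_{3k-1},A_{k-1}^3)$ or $(E_6,D_4)$. In the first case $k\le2$. Then $\beta$ comes from two supercuspidal representations of $F^\times$, $\GL_2(F)$ or $D^\times$, and $t\le2$.

In the second case $G$ is split, and $\beta$ has shape $(D_5,D_4)$. We compute $\mu_\beta$ in $\GSpin_{10}$, from a representation $\chi\otimes\sigma_0$ of $\GL_1\times\GSpin_8$. At a zero of $\mu_\beta$ the character $\chi^2$ is prescribed, so $n_\beta\le2$. We have $x'_\beta=0$, and $x_\beta\in\{1,2\}$ by (M). So we may assume that $n_\beta=x_\beta=2$, which gives $t=4$ and $|h_\beta|^2=4$. The bound in (M) is then attained:
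\begin{equation}\label{eq:full}
\text{two unramified twists of $\chi$ have $x_\rho=2$, and every other $\rho$ has $x_\rho=1/2$.}
\end{equation}
Each embedding of $\Spin_8$ in a larger spin group singles out one of its three $8$-dimensional representations. All three occur among the roots $\beta$, as they do in $(E_6,D_4)$. Two extensions to $\GSpin_8$ of a representation of $\Spin_8$ differ by a character, which extends to the larger general spin groups. So \eqref{eq:full} may be used for each of these embeddings. There are three possibilities for $(G,M)$.

\emph{Type $(E_7,D_4)$.} The roots $\alpha=e_i$ have shape $(A_1,\emptyset)$. So $a_\alpha=b_\alpha=1$ and $|h_\alpha|^2=2$. This is (U3).

\emph{Type $(E_8,D_4A_1)$.} The roots $\alpha=e_i$ have shape $(D_6,D_4A_1)$, and $|\bar\alpha|^2=1/2$. By \eqref{eq:full}, $(x_\alpha,x'_\alpha)=(1/2,0)$. Since $|h_\alpha|^2$ is $2$ or $8$, we have $n_\alpha=2$ or $n_\alpha=4$. The first value gives (U3). The second gives $a_\alpha=b_\alpha=2$, which falls under (U2).

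\emph{Type $(E_8,D_4)$.} The roots of $A_M$ form a system of type $F_4$, whose $24$ short roots are the roots $\beta$. A long root is the difference of two orthogonal short roots. These span a Levi subgroup of type $D_6$, in which we compute with a representation $\chi_1\otimes\chi_2\otimes\sigma_0$. By \eqref{eq:full}, $\chi_1\chi_2^{-1}$ is unramified, so the long root lies in $\Sigma$. Thus $\Sigma$ has type $F_4$, contrary to assumption.
\end{proof}

If $\Sigma$ has type $B_2$ or $G_2$, then by \cite{How80} the pair $(G,M)$ is one of the following. Here $\alpha$ and $\beta$ represent the two classes of reflections, and the lengths refer to the split form.
\begin{equation}\label{eq:table}
\begin{array}{llllll}
(G,M)&\Sigma&\text{shape of }\alpha&|\bar\alpha|^2&\text{shape of }\beta&|\bar\beta|^2\\ \hline
(E_7,A_5)&G_2&(A_1,\emptyset)&2&(D_6,A_5)&2/3\\
(E_7,A_2A_1^3)&G_2&(A_3,A_1^2)&1&(D_5,A_2A_1^2)&1/3\\
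(E_8,D_4A_2)&G_2&(D_5,D_4)&1&(D_7,D_4A_2)&1/3\\
(E_8,E_6)&G_2&(A_1,\emptyset)&2&(E_7,E_6)&2/3\\
(E_7,D_4A_1)&B_2&(D_5,D_4)&1&(D_6,D_4A_1)&1/2\\
(E_8,D_6)&B_2&(D_7,D_6)&1&(E_7,D_6)&1/2\\
(E_8,A_3^2)&B_2&(A_7,A_3^2)&1/2&(D_7,A_3^2)&1/4\\
(E_8,A_2^2A_1^2)&B_2&(D_5,A_2A_1^2)&1/3&(E_6,A_2^2A_1)&1/6
\end{array}
\end{equation}

\begin{proposition}\label{prop:rank2}
If $\Sigma$ has type $B_2$ or $G_2$, the group $G$ is split and $\sigma$ is generic, then $L$ is unipotent.
\end{proposition}

\begin{proof}
There is no second $L$-function when the unipotent radical is abelian. For the shapes $(D_5,A_2A_1^2)$ and $(D_7,D_4A_2)$, the second $L$-function is the standard one of a supercuspidal representation of $\GL_3$, and so equals $1$. By (S), we have $(x,x')=(1,0)$ for every $\alpha$ in the table, and for $\beta$ in the first four rows.

In type $G_2$ the labels are therefore $n_\alpha$ and $n_\beta$. We have $|\bar\alpha|/|\bar\beta|=3^{1/2}$ and $|h_\alpha|/|h_\beta|=3^{\pm1/2}$. So $n_\beta/n_\alpha$ is $1$ or $3$, and (U4) applies.

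In type $B_2$ we find in the same way that $n_\beta/n_\alpha$ is $1$ or $2$. Both labels of $\alpha$ equal $n_\alpha$. If $n_\beta=n_\alpha$, then $n_\alpha$ divides $2a_\beta$ and $2b_\beta$ by (S). If $n_\beta=2n_\alpha$, then $h_\beta$ is long. So $x'_\beta=0$, and $a_\beta=b_\beta\in\{n_\alpha,2n_\alpha\}$. In both cases (U2) applies with $t=n_\alpha$.
\end{proof}

\subsection{On Lusztig's conjecture}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may replace $(G,M,\sigma)$ by $(G',M',\sigma')$. Then $G$ is absolutely simple and simply connected, and $\Sigma$ is irreducible and spans $\mathfrak a_M^*$. Groups of type $E_7$ and $E_8$ split over an unramified extension, and the orders of their Weyl groups have no prime factor greater than $7$. So condition 3 in the list of exceptions follows from \cite{Oha25,Oha24}. By \cite[Theorem D]{Sol25}, a block over a local function field has the same parameters as a block of the corresponding group over a $p$-adic field. Thus we may assume that $F$ has characteristic zero.

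If $\Sigma$ is simply laced, we use Theorem \ref{thmA} and (U1). By \cite[Theorems B, E and F]{Sol25}, the conjecture holds in the following cases:
\begin{itemize}
\item classical groups that are not quaternionic;
\item all forms of $G_2$, $F_4$ and $E_6$;
\item principal series of quasi-split groups, which covers components of rank two in the triality forms of $D_4$;
\item components of type $F_4$ in any group.
\end{itemize}

Suppose that $G$ is quaternionic and $\Sigma$ is not simply laced. In the skew-hermitian case we pass to the general spin group. Then $M=\GL_m(D)^r\times G_0$, and up to scaling $\Sigma$ consists of the roots $\pm e_i\pm e_j$ and $\pm e_i$. The components of $\sigma$ on the factors $\GL_m(D)$ are unramified twists of a single $\rho$. Both labels of $e_i\pm e_j$ equal the integer $t$ of Proposition \ref{prop:quat}, and that proposition shows that (U2) applies.

There remain the components of type $B_r$, $C_r$ or $G_2$ in $E_7$ and $E_8$. Proposition \ref{prop:rank3} treats those of rank at least three. Proposition \ref{prop:rank2} treats those of rank two when $G$ is split and $\sigma$ is generic. Genericity is automatic if $G$ is split and all simple factors of $M$ have type $A$. The other entries of \eqref{eq:table}, and the non-split form of $E_7$, are the cases listed in condition 2.
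\end{proof}

\begin{remark}
In the excepted cases the labels are integers by Theorem \ref{thmA}, and only their ratios are in question. For $(E_8,E_6)$, for instance, one label equals $1$, and Conjecture \ref{conj} predicts that the other is $1$, $3$ or $9$. We do not know how to prove this for non-generic $\sigma$ of positive depth when $p\le7$.
\end{remark}

\begin{thebibliography}{DHKM24}

\bibitem[AMS22]{AMS22} A.-M. Aubert, A. Moussaoui and M. Solleveld, \emph{Affine Hecke algebras for classical $p$-adic groups}, arXiv:2211.08196.

\bibitem[Cas]{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[Dat05]{Dat05} J.-F. Dat, \emph{$\nu$-tempered representations of $p$-adic groups, I: $\ell$-adic case}, Duke Math. J. \textbf{126} (2005).

\bibitem[DHKM24]{DHKM24} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:2203.04929.

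\bibitem[Gre55]{Gre55} J. A. Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. \textbf{80} (1955).

\bibitem[Hei04]{Hei04} V. Heiermann, \emph{D\'ecomposition spectrale et repr\'esentations sp\'eciales d'un groupe r\'eductif $p$-adique}, J. Inst. Math. Jussieu \textbf{3} (2004).

\bibitem[HL80]{HL80} R. B. Howlett and G. I. Lehrer, \emph{Induced cuspidal representations and generalised Hecke rings}, Invent. Math. \textbf{58} (1980).

\bibitem[How80]{How80} R. B. Howlett, \emph{Normalizers of parabolic subgroups of reflection groups}, J. London Math. Soc. (2) \textbf{21} (1980).

\bibitem[Lus95]{Lus95} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Internat. Math. Res. Notices (1995), no.~11.

\bibitem[Lus02]{Lus02} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups, II}, Represent. Theory \textbf{6} (2002).

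\bibitem[Lus20]{Lus20} G. Lusztig, \emph{Open problems on Iwahori--Hecke algebras}, arXiv:2006.08535.

\bibitem[Mey06]{Mey06} R. Meyer, \emph{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem[M{\oe}14]{Moe14} C. M{\oe}glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. \textbf{614} (2014).

\bibitem[MS14]{MS14} A. M\'inguez and V. S\'echerre, \emph{Types modulo $\ell$ pour les formes int\'erieures de $\GL_n$ sur un corps local non archim\'edien}, Proc. London Math. Soc. (3) \textbf{109} (2014).

\bibitem[MT25]{MT25} G. Moss and J. Trias, \emph{The universal Harish-Chandra $j$-function}, arXiv:2509.20169.

\bibitem[Oha24]{Oha24} K. Ohara, \emph{A comparison of endomorphism algebras}, J. Algebra \textbf{659} (2024).

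\bibitem[Oha25]{Oha25} K. Ohara, \emph{On parameters of Hecke algebras for $p$-adic groups}, arXiv preprint, May 2025.

\bibitem[SS97]{SS97} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem[S\'ec05]{Sec05} V. S\'echerre, \emph{Repr\'esentations lisses de $\GL_m(D)$, III: types simples}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005).

\bibitem[S\'eSt08]{SeSt08} V. S\'echerre and S. Stevens, \emph{Repr\'esentations lisses de $\GL_m(D)$, IV: repr\'esentations supercuspidales}, J. Inst. Math. Jussieu \textbf{7} (2008).

\bibitem[Sha90]{Sha90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. (2) \textbf{132} (1990).

\bibitem[Sol22]{Sol22} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra \textbf{606} (2022).

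\bibitem[Sol25]{Sol25} M. Solleveld, \emph{Parameters of Hecke algebras for Bernstein components of $p$-adic groups}, Indag. Math. (N.S.) \textbf{36} (2025); arXiv:2103.13113.

\bibitem[TV16]{TV16} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. (2) \textbf{183} (2016).

\bibitem[Vig96]{Vig96} M.-F. Vign\'eras, \emph{Repr\'esentations $\ell$-modulaires d'un groupe r\'eductif $p$-adique avec $\ell\ne p$}, Progr. Math. 137, Birkh\"auser, 1996.

\bibitem[Wal03]{Wal03} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003).

\bibitem[Zal72]{Zal72} A. E. Zalesskii, \emph{On a problem of Kaplansky}, Soviet Math. Dokl. \textbf{13} (1972).

\end{thebibliography}
\end{document}
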